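\documentclass[a4paper]{llncs}
\usepackage{fullpage,amsmath,amssymb}
\spnewtheorem{clm}{Claim}{\itshape}{\rmfamily}
\newcommand{\tp}{\mathrm{top}}

\title{Balancing facility loads in Uniform Capacitated $k$-Median with $1+\epsilon$ capacity violation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The load of a facility is the total distance to its clients. Capacitated $k$-Median minimizes the sum of the loads, and constant factor approximations with $1+\epsilon$ capacity violation are known for it. They say little about individual loads. For the maximum load, no ratio $o(k)$ has been published for general metrics, even without capacities.

We give a deterministic constant factor approximation for every monotone symmetric norm of the loads. It opens at most $k$ facilities and violates uniform hard capacities by a factor of $1+\epsilon$. Distances may be raised to any fixed power, so the result also covers $k$-means costs. The main new step fixes the number of facilities by oversampling rare local events of an LP solution and keeping those whose displaced demand can be spread out.
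\end{abstract}

\section{Introduction}

An instance consists of facilities $F$, clients $C$, a metric $d$ on $F\cup C$, a capacity $u\in\mathbb N^+$ and an integer $k\le|F|$. Let $n=|F|+|C|$. A solution opens at most $k$ distinct facilities and assigns each client to one of them. It is \emph{feasible} if no facility gets more than $u$ clients. Fix an integer $p\ge1$ and let $c(i,j)=d(i,j)^p$. The \emph{load} $L_i$ of an open facility $i$ is the sum of $c(i,j)$ over its clients. We minimize $g(L)$, where $g$ is a monotone symmetric norm on $\mathbb R^k$ and $L$ is padded with zeros. The works discussed below take $p=1$.

For $g=\ell_1$ this is uniform capacitated $k$-median. Charikar et al.~\cite{CGTS} approximated it within a constant while tripling the capacities. Li~\cite{Li15,Li16} used stronger relaxations to keep the capacities and open $(1+\epsilon)k$ facilities. Byrka, Rybicki and Uniyal~\cite{BRU} opened only $k$, with ratio $O(1/\epsilon^2)$ and capacity violation $1+\epsilon$. Demirci and Li~\cite{DL16} obtained a constant ratio with the same violation for general capacities, and Dai and Li~\cite{DL26} recently made the running time polynomial in $1/\epsilon$. Without violation, the best published ratio is $O(\log k)$~\cite{ABMMW}.

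For $g=\ell_\infty$ and $u=|C|$ we get minimum-load $k$-facility location, also called min-max star cover. Even et al.~\cite{EGKRS} and Arkin et al.~\cite{AHL} gave bicriteria algorithms for $F=C$. Gamlath and Grinberg~\cite{GG} obtained ratio $O(1/\epsilon^2)$ with $(1+\epsilon)k$ facilities. With $k$ facilities, Ahmadian et al.~\cite{ABFJSS} gave approximation schemes for lines and trees, but for general metrics only the ratio $O(k)$ inherited from $k$-median has been published. Herold, Kipouridis and Spoerhase~\cite{HKS1,HKS2}, who study general norms of cluster costs, record $o(k)$ as open. With capacities we know of no bound for the maximum load beyond the $O(k/\epsilon^2)$ implied by~\cite{BRU}.

The two requirements interfere with each other. Algorithms for capacities send the demand of a closed facility to a few nearby ones, which can make a single load very large. Algorithms for loads spread that demand and scale up fractional assignments by a constant, which a $1+\epsilon$ violation does not allow.

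\subsection{Our results and techniques}

Let $\tp_m(L)$ denote the sum of the $m$ largest entries of $L$.

\begin{theorem}\label{thm:main}
Let $\epsilon\in(0,1]$. A deterministic algorithm, running in time $n^{O(1/\epsilon)}$ times a polynomial in the input size, outputs a list of solutions with the following properties. Each opens at most $k$ facilities and assigns at most $\lceil(1+\epsilon)u\rceil$ clients to each of them. For every feasible solution, with load vector $L^*$, some solution in the list satisfies
\[
\tp_m(L)\le (O(1/\epsilon))^{p+6}\cdot\tp_m(L^*)\qquad\text{for all } m\le k .
\]
\end{theorem}

Domination of all the sums $\tp_m$ implies domination in every monotone symmetric norm (see~\cite{CS}). So the best solution in the list is a constant factor approximation for any such norm. In particular we get one for capacitated minimum-load $k$-facility location, and $u=|C|$ gives one for the uncapacitated problem. The theorem does not remove the capacity violation, and for $g=\ell_1$ its dependence on $\epsilon$ is worse than that of~\cite{BRU}.

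Our rounding treats small isolated clusters, called \emph{islands}, by a local relaxation. It rests on two ideas.

First, every piece of displaced demand is charged to an edge of the LP solution, its \emph{ticket}. If a ticket is expensive compared with the load of its facility, the piece follows the ticket, and such pieces are too few to threaten the capacities. Otherwise the piece is routed by capacity alone, and such pieces are too cheap to threaten the loads.

Second, we give each island a number of facilities that the LP chooses with constant probability. This may exceed $k$, but only because of rare events in which an island uses fewer facilities. Rare events can be oversampled. A sampled event is usable as soon as half of its tickets are uncongested, and this happens with constant probability.

Several ingredients come from earlier work. Islands play the role of the black components of~\cite{Li16,BRU}. Using optima of local instances inside valid inequalities is due to Dai and Li~\cite{DL26}. The round-or-cut method goes back to~\cite{CFLP,ASS}. The treatment of norms follows Chakrabarty and Swamy~\cite{CS}. Sampling with alterations is standard for packing problems~\cite{BKNS}, and the last step combines filtering~\cite{LV} with the rounding of Shmoys and Tardos~\cite{ST}.

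\section{Linear Program}\label{sec:lp}

Throughout, $\ell=\lceil24/\epsilon\rceil$ and $\theta=1/(64\ell^3)$. Fix a feasible \emph{reference solution} with load vector $L^*$, and open unused facilities until it has exactly $k$. A solution with all loads zero can be found directly, location by location, so assume $L^*\ne0$.

Let $T$ be the least power of two with $T\ge\max_iL_i^*$. The \emph{levels} are the numbers $T/2^t$ for $0\le t\le\lceil\log_2k\rceil$. The level of an open facility $i$ is the least level that is at least $L_i^*$. Let $N_\tau\ge1$ be the number of open facilities of level at least $\tau$, rounded up to a power of two.

The maximum load is within a factor $n$ of some $c(i,j)$, and there are $O(k^2)$ possible monotone sequences $(N_\tau)$. We therefore try all choices of $T$ and $(N_\tau)$, and analyze the correct one. Put $B(t)=\sum_{\tau>t}\tau N_\tau$.

\begin{clm}\label{clm:levels}
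For every $m\le k$ there is $t>0$ with $mt+B(t)\le20\,\tp_m(L^*)$.
\end{clm}
\begin{proof}
The level $\tau_i$ of facility $i$ is at most $2L_i^*+T/k$. So the $m$ largest levels sum to at most $4\,\tp_m(L^*)$. Let $t$ be the $m$-th largest level. Then $B(t)\le2\sum_i\sum_{t<\tau\le\tau_i}\tau\le4\sum_{i:\tau_i>t}\tau_i$, and the claim follows. \qed
\end{proof}

A \emph{copy} $a=(i,\tau)$ stands for opening facility $i_a=i$ at level $\tau_a=\tau$. An \emph{edge} is a pair $e=(a,j)$ with $j\in C$ and $c(i_a,j)\le\tau_a$. It has length $d_e=d(i_a,j)$, cost $c_e=c(i_a,j)$, level $\tau_e=\tau_a$ and \emph{weight}
\[
w_e=1/u+c_e/\tau_e\le2 .
\]
The basic LP has a variable $y_a$ for each copy and a variable $x_e$ for each edge. We write $y_i=\sum_\tau y_{(i,\tau)}$, and call $y(X)=\sum_{i\in X}y_i$ the \emph{volume} of $X\subseteq F$.
\begin{align}
&y(F)=k,\qquad y_i\le1 &&\forall i;\label{lp:k}\\
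&\textstyle\sum_ax_{a,j}=1,\qquad 0\le x_{a,j}\le y_a&&\forall j,a;\label{lp:x}\\
&\textstyle\sum_jx_{a,j}\le uy_a,\qquad\sum_jc(i_a,j)\,x_{a,j}\le\tau_ay_a&&\forall a;\label{lp:cap}\\
&\textstyle\sum_iy_{(i,\tau)}\le N_\tau&&\forall\tau.\label{lp:lev}
\end{align}
The reference solution gives an integral point $(x^*,y^*)$ of this LP. Constraint~\eqref{lp:cap} implies
\begin{equation}\label{eq:w}
\textstyle\sum_jw_{a,j}\,x_{a,j}\le2y_a\qquad\forall a.
\end{equation}

We strengthen the LP with respect to a \emph{layout}, which has two parts. The first is a family of \emph{islands} $I=(F_I,C_I)$, with pairwise disjoint sets $F_I\subseteq F$ and pairwise disjoint sets $C_I\subseteq C$. A \emph{unit} is an island or a single facility outside all islands, and its volume is that of its facilities. The second part is a partition of the units into \emph{blocks}, each containing at most $4\ell$ islands.

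A \emph{resource} is a level or a block. Every edge \emph{uses} two resources: its level and the block of its facility. Let $E_I$ be the set of edges from clients in $C_I$ to facilities outside $F_I$.

The \emph{states} of $I$ are the integers $s$ with $0\le s\le\min(2\ell-1,|F_I|)$. Consider opening $s$ facilities of $F_I$ and assigning $C_I$ to them partially and fractionally, using only pairs of cost at most $\tau$, so that each facility gets demand at most $u$ and load at most $\tau$. Let $\Delta(I,s,\tau)$ be the least possible unassigned demand. It is non-increasing in $\tau$. We compute it by enumerating the facility sets and solving an LP for each.

We add the following nonnegative variables.
\begin{itemize}
\item $z^I_{s,\tau}$ indicates that $F_I$ has $s$ open facilities whose largest level is $\tau$ (take $\tau=T$ if $s=0$). We write $z^I_s=\sum_\tau z^I_{s,\tau}$.
\item $z^I_\bot$ indicates that $F_I$ has at least $2\ell$ open facilities, and $h_I$ counts those beyond $2\ell$. For a unit $U=\{i\}$ outside the islands we put $h_U=y_i$.
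\item $f^{I,s}_e$, for $e\in E_I$, indicates that $I$ is in state $s$ and $e$ is part of the solution. For a resource $\rho$, let $W^{I,s}(\rho)$ be the sum of $w_ef^{I,s}_e$ over the edges $e\in E_I$ that use $\rho$.
\end{itemize}
The constraints are
\begin{align}
&\textstyle\sum_sz^I_s+z^I_\bot=1,\qquad\sum_ss\,z^I_s+2\ell z^I_\bot+h_I=y(F_I)&&\forall I;\label{l:count}\\
&\textstyle\sum_\tau\Delta(I,s,\tau)\,z^I_{s,\tau}\le\sum_{e\in E_I}f^{I,s}_e&&\forall I,s;\label{l:exit}\\
&\textstyle\sum_sf^{I,s}_e\le x_e&&\forall I,\ e\in E_I;\label{l:x}\\
&\textstyle\sum_I\sum_{s\ge1}\sum_{\tau'\ge\tau}z^I_{s,\tau'}\le N_\tau&&\forall\tau;\label{l:lev}\\
&W^{I,s}(\tau)\le2N_\tau z^I_s&&\forall I,s,\tau;\label{l:cond}\\
&\textstyle\sum_{I,s}\big(W^{I,s}(b)-16\ell^2z^I_s\big)^+\le2\sum_{U\in b}h_U&&\forall\text{ blocks }b.\label{l:block}
\end{align}

\begin{lemma}\label{lem:valid}
For every layout, $(x^*,y^*)$ extends to a solution of \eqref{l:count}--\eqref{l:block}.
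\end{lemma}
\begin{proof}
Give the variables their stated meaning. Constraints \eqref{l:count} and \eqref{l:x} are immediate. Constraint~\eqref{l:exit} holds because the reference assignment inside $I$ is one of those considered in the definition of $\Delta$. Each island counted in \eqref{l:lev} contains its own facility of level at least $\tau$. Constraint~\eqref{l:cond} follows from \eqref{lp:lev} and \eqref{eq:w}.

A block $b$ has at most $8\ell^2+\sum_{U\in b}h_U$ open facilities. By \eqref{eq:w}, the solution edges that use $b$ have total weight at most twice this number. Constraint~\eqref{l:block} follows, since $\sum_I(W_I-\Gamma)^+\le(\sum_IW_I-\Gamma)^+$ for nonnegative $W_I$ and $\Gamma$. \qed
\end{proof}

With auxiliary variables for the positive parts, \eqref{l:count}--\eqref{l:block} is a linear system of polynomial size in which $(x,y)$ appears only in the constant terms. If it is infeasible for a given $(x,y)$, Farkas' lemma yields a linear inequality of polynomial bit size that is violated by $(x,y)$. By Lemma~\ref{lem:valid} it is satisfied by $(x^*,y^*)$.

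We run the ellipsoid method~\cite{GLS} on the basic LP. For each point that satisfies the basic LP, we build the layout described in the next section, and return such an inequality if there is one. As $(x^*,y^*)$ is never cut off, after polynomially many steps we reach a point for which the system of its own layout is feasible.

\section{Rounding Algorithm}

Assume $k\ge\ell$; smaller $k$ is handled in the proof of Theorem~\ref{thm:main}. Let $(x,y)$ satisfy the basic LP. We first build its layout.

For $v\in F\cup C$, let $Q(v)$ be the least radius for which the closed ball around $v$ has volume at least $\ell$. Note that $|Q(v)-Q(v')|\le d(v,v')$. Put $\gamma=1/(100\ell)$ and $F_j=\{i\in F: d(i,j)<\gamma Q(j)\}$.

\begin{definition}
An edge of client $j$ is \emph{short} if its facility lies in $F_j$, and \emph{long} otherwise. Client $j$ is a \emph{resident} if its short edges have total $x$-value more than $1-1/\ell$, and is \emph{free} otherwise. Two residents $j,j'$ are adjacent if $F_j\cap F_{j'}\neq\emptyset$. Each connected component $C_I$ of residents forms an island, with $F_I=\bigcup_{j\in C_I}F_j$.
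\end{definition}

The sets $F_I$ are disjoint, and every edge of $E_I$ is long.

\begin{clm}\label{clm:island}
For every $j\in C_I$, all of $F_I\cup C_I$ lies within distance $Q(j)/7$ of $j$. Moreover, $1/2<y(F_I)<\ell$.
\end{clm}
\begin{proof}
Let $q=Q(j)$, which is positive as $F_j\ne\emptyset$. Adjacent residents $j',j''$ satisfy $d(j',j'')\le\gamma(2Q(j')+d(j',j''))$, so $d(j',j'')\le2\gamma Q(j')/(1-\gamma)$.

Consider a path $j=j_0,j_1,\dots$ of residents. For $t\le4\ell$ we have $d(j,j_t)\le3\gamma tq\le0.12q$. This follows by induction, because the bound gives $Q(j_t)\le1.12q$, so that the next step has length at most $3\gamma q$. Hence $F_{j_t}$ lies within $0.12q+1.12\gamma q\le q/7$ of $j$.

Suppose that some shortest path from $j$ has $4\ell$ steps. Then $F_{j_0},F_{j_2},\dots,F_{j_{4\ell}}$ are disjoint, and each has volume more than $1/2$ by \eqref{lp:x}. This puts volume more than $\ell$ within distance $q/7$ of $j$, contradicting the definition of $Q(j)$. So all shortest paths from $j$ have fewer steps, which proves the first statement. The volume bounds follow from $F_j\subseteq F_I$ and $q/7<Q(j)$. \qed
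\end{proof}

Give each unit $U$ a base point $o_U$: a resident if $U$ is an island, and its facility otherwise. All facilities of $U$ are within $Q(o_U)/7$ of $o_U$.

Scan the clients by non-decreasing $Q$, and make $j$ a \emph{center} unless an earlier center is within $8Q(j)$. Then every client $j$ has a center within $8Q(j)$, and distinct centers satisfy $d(v,v')>8\max(Q(v),Q(v'))$. Each unit $U$ joins the \emph{group} of the center nearest to $o_U$. Let $r_U$ be the distance to that center.

Sort each group by non-decreasing $r_U$, and cut it from the front into minimal runs of volume at least $\ell$. These runs, and a possible last run of smaller volume, are the blocks. By Claim~\ref{clm:island}, a block has volume less than $2\ell$ and so contains at most $4\ell$ islands. This completes the layout.

\begin{clm}\label{clm:first}
In the group of a center $v$, the first block has volume at least $\ell$, and its units satisfy $r_U\le2Q(v)$.
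\end{clm}
\begin{proof}
Let $U$ contain a facility within $Q(v)$ of $v$. Then $d(v,o_U)\le Q(v)+(Q(v)+d(v,o_U))/7$, so $d(v,o_U)\le2Q(v)$. Every other center is more than $6Q(v)$ away from $o_U$, so $U$ is in the group of $v$. These units have total volume at least $\ell$. \qed
\end{proof}

The \emph{reach} of a unit $U$ is the shortest prefix of its group that contains both $U$ and the first block.

\begin{lemma}\label{lem:reach}
Let $j$ be a client, $i$ a facility of a unit $U$, and $i'$ a facility in the reach of $U$. Then $d(j,i')\le44\,(d(j,i)+Q(j))$.
\end{lemma}
\begin{proof}
Put $D=d(j,i)+Q(j)$. We have $d(i,o_U)\le Q(o_U)/7\le(D+d(i,o_U))/7$, so $d(j,o_U)\le2D$. As $j$ has a center within $8Q(j)$, we get $r_U\le10D$. The center $v$ of the group of $U$ thus satisfies $d(j,v)\le12D$ and $Q(v)\le13D$.

Let $U'$ be the unit of $i'$. By Claim~\ref{clm:first}, $r_{U'}\le\max(r_U,2Q(v))\le26D$. Hence $d(j,o_{U'})\le38D$ and $d(o_{U'},i')\le39D/7\le6D$. \qed
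\end{proof}

From now on we fix a solution of \eqref{l:count}--\eqref{l:block} for this layout. By \eqref{lp:lev} and \eqref{eq:w},
\begin{equation}\label{eq:res}
\sum_{e\text{ uses }b}w_ex_e\le4\ell\quad\text{for each block }b,\qquad\qquad\sum_{e\text{ uses }\tau}w_ex_e\le2N_\tau\quad\text{for each level }\tau.
\end{equation}

For each state with $z^I_s>0$, let $\tau^I_s$ be a median level under the distribution $(z^I_{s,\tau}/z^I_s)_\tau$. The \emph{plan} $(I,s)$ consists of $s$ facilities and a partial assignment that attain $\Delta(I,s,\tau^I_s)$. Half of the distribution lies at or below the median, and half lies at or above it. So \eqref{l:exit} and \eqref{l:lev} give
\begin{align}
&\Delta(I,s,\tau^I_s)\le\frac2{z^I_s}\sum_{e\in E_I}f^{I,s}_e,\label{eq:plan}\\
&\sum_{(I,s):\ s\ge1,\ \tau^I_s=\tau}z^I_s\le2N_\tau\qquad\forall\tau.\label{eq:planlev}
\end{align}

\subsection{Choosing the islands that shrink}

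By \eqref{l:count} and $y(F_I)<\ell$ we have $z^I_\bot<1/2$. So one of the at most $2\ell$ states has $z^I_s\ge1/(4\ell)\ge\theta$. Let $m_I$ be the least state with $z^I_s\ge\theta$. This is the number of facilities we would like to give to $I$.

If $m_I\ge1$, let $s_I$ be a state below $m_I$ of largest $z^I_s$, and put $z_I=z^I_{s_I}<\theta$. If $m_I=0$, put $z_I=0$. Define $\delta_I=\sum_{s<m_I}(m_I-s)z^I_s$. From \eqref{l:count} and $m_I<2\ell$ we get
\begin{equation}\label{eq:delta}
m_I\le y(F_I)+\delta_I-h_I,\qquad\qquad\delta_I\le2\ell^2z_I .
\end{equation}

Thus $\delta_I$ bounds what $I$ may take in excess of its volume. We recover this excess in two ways. We will discard a $1/\ell$ fraction of $H=\sum_Uh_U$. We will also let some islands \emph{shrink}, which means that they use plan $(I,s_I)$ and give up one facility.

\begin{lemma}\label{lem:shrink}
We can compute in polynomial time a set $\mathcal K$ of islands with $z_I>0$, and sets $G_I\subseteq E_I$ for $I\in\mathcal K$, with the properties below. Here $g_e=f^{I,s_I}_e/z_I$ if $I\in\mathcal K$ and $e\in G_I$, and $g_e=0$ for all other edges.
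\begin{enumerate}
\item\label{s:size} $|\mathcal K|\ge\sum_I\delta_I-H/\ell$.
\item\label{s:one} Each block contains at most one island of $\mathcal K$.
\item\label{s:half} For $I\in\mathcal K$, the set $G_I$ carries at least half of $\sum_{e\in E_I}f^{I,s_I}_e$.
\item\label{s:load} The sum of $w_eg_e$ over the edges using a resource is at most $640\ell^3$ for a block, and at most $640\ell^2N_\tau$ for a level $\tau$.
\item\label{s:lev} For each $\tau$, at most $640\ell^2N_\tau$ islands $I\in\mathcal K$ have $s_I\ge1$ and $\tau^I_{s_I}=\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an island with $z_I>0$ \emph{wasteful} if $W^{I,s_I}(b)>5\ell^3z_I$ for some block $b$, and a \emph{candidate} otherwise. A wasteful island contributes at least $4\ell^3z_I$ to the left side of \eqref{l:block} for that block. Summing over the blocks shows that the wasteful islands have total $z_I$ at most $H/(2\ell^3)$. By \eqref{eq:delta}, their total $\delta_I$ is at most $H/\ell$. So for Property~\ref{s:size} it suffices to get $|\mathcal K|\ge2\ell^2Z$, where $Z$ is the sum of $z_I$ over the candidates.

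For a candidate $I$, let $\chi_I(\tau)=1$ if $s_I\ge1$ and $\tau^I_{s_I}=\tau$, and let $\chi_I(\tau)=0$ otherwise. Define its use of a resource by
\[
\mu_I(b)=\frac{W^{I,s_I}(b)/z_I}{320\ell^3},\qquad\qquad
\mu_I(\tau)=\frac{W^{I,s_I}(\tau)/z_I+\chi_I(\tau)}{320\ell^2N_\tau}.
\]
These numbers are at most $1$, by the definition of a candidate and by \eqref{l:cond}.

Sample each candidate independently with probability $4\ell^2z_I<1$, and let $\xi_I$ be the indicator that $I$ is sampled. By \eqref{l:x}, \eqref{eq:res} and \eqref{eq:planlev}, every resource $\rho$ has $\mathbb E\sum_I\xi_I\mu_I(\rho)\le1/20$.

Let $\lambda_I(\rho)=\sum_{I'\ne I}\xi_{I'}\mu_{I'}(\rho)$, and let $n_I$ be the number of other sampled candidates in the block of $I$. Let $\pi_e$ be $f^{I,s_I}_e$ normalized to sum to $1$ over $E_I$, or $0$ if all these values vanish. Writing $b_e$ for the block used by $e$, put
\[
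\phi_I=n_I+\lambda_I(\tau^I_{s_I})+2\sum_{e\in E_I}\pi_e\big(\lambda_I(b_e)+\lambda_I(\tau_e)\big).
\]
This quantity is independent of $\xi_I$. Since $\mathbb En_I\le4\ell\cdot4\ell^2\theta=1/4$, we have $\mathbb E\phi_I\le\frac14+\frac1{20}+\frac4{20}=\frac12$.

Therefore $\Xi=\sum_I\xi_I(1-\phi_I)$ has expectation at least $2\ell^2Z$. It is an explicit multilinear polynomial of degree two in $\xi$. By the method of conditional expectations we find an outcome with $\Xi\ge2\ell^2Z$. For this outcome let
\[
\mathcal K=\{I:\xi_I=1,\ \phi_I<1\},\qquad G_I=\{e\in E_I:\lambda_I(b_e)+\lambda_I(\tau_e)\le1\}.
\]

We have $|\mathcal K|\ge\Xi$, which gives Property~\ref{s:size}. For $I\in\mathcal K$, the bound $\phi_I<1$ implies $n_I=0$ and $\pi(E_I\setminus G_I)<1/2$. This gives Properties~\ref{s:one} and~\ref{s:half}.

Finally, suppose that a sum in Property~\ref{s:load} or a count in Property~\ref{s:lev} is nonzero for a resource $\rho$. Then $\lambda_I(\rho)\le1$ for some $I\in\mathcal K$. Hence $\sum_{I'}\xi_{I'}\mu_{I'}(\rho)\le2$, which gives the stated bounds. \qed
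\end{proof}

\subsection{Opening the facilities}

An island $I\notin\mathcal K$ opens the $m_I$ facilities of plan $(I,m_I)$. An island $I\in\mathcal K$ opens the facilities of plan $(I,s_I)$, and adds arbitrary facilities of $F_I$ until it has $m_I-1$. For a unit $U$ that is not an island, put $m_U=0$.

The remaining volume is rounded along each group. Define the \emph{spare volume} of a unit by $\sigma_U=(y(U)-h_U/\ell-m_U)^+$. Let $O_t$ be the total spare volume of the first $t$ units of a group. The $t$-th unit $U$ opens $\lfloor O_t\rfloor-\lfloor O_{t-1}\rfloor$ further facilities of its own. This number is at most $\lceil\sigma_U\rceil$. Since $y(U)$ and $m_U$ are both at most the number of facilities in $U$, enough closed facilities are available.

\begin{lemma}\label{lem:open}
At most $k$ facilities are open. Every block of volume at least $\ell$ contains an open facility. Every prefix $P$ of a group that contains the first block has at least $(1-4/\ell)\,y(P)$ open facilities.
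\end{lemma}
\begin{proof}
We have $m_U+\sigma_U=\max(m_U,\,y(U)-h_U/\ell)$. For an island, \eqref{eq:delta} bounds this by $y(U)+\delta_U-h_U/\ell$. For any other unit it equals $y(U)-h_U/\ell$. So the number of open facilities is at most $k+\sum_I\delta_I-H/\ell-|\mathcal K|\le k$, by Property~\ref{s:size} of Lemma~\ref{lem:shrink}.

As $h_U\le y(U)$, we also have $m_U+\sigma_U\ge(1-1/\ell)y(U)$. A run of consecutive units loses less than one facility to the floors, and at most one facility to shrinking in each block that it meets. A block of volume at least $\ell$ therefore keeps at least $\ell-3>0$ facilities. The prefix $P$ meets at most $y(P)/\ell+1$ blocks. It keeps at least $(1-2/\ell)y(P)-2$ facilities, and this is at least $(1-4/\ell)y(P)$ because $y(P)\ge\ell$. \qed
\end{proof}

\subsection{Routing the demand}

We now construct a fractional assignment, together with labels that certify its loads.

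\begin{definition}
An \emph{$(\alpha,\beta)$-labelled assignment} splits the unit demand of each client into pieces. A piece of client $j$ has an amount $q$, an open facility $i$, a level $\tau$ and a weight $w\in[0,2]$, with $c(i,j)\le\alpha w\tau$. Its \emph{mass} is $qw$. The pieces at each facility have total amount at most $(1+\epsilon/3)u$ and total mass at most $\beta$. The pieces of each level $\tau$ have total mass at most $\beta N_\tau$.
\end{definition}

\begin{lemma}\label{lem:route}
We can compute an $(\alpha,\beta)$-labelled assignment to the open facilities with $\alpha=(6400\ell)^p$ and $\beta=5000\ell^5$.
\end{lemma}
\begin{proof}
\emph{Planned pieces.} Each island first assigns its residents according to its plan $(I,s)$. A piece sent from $j$ to $i$ gets level $\tau^I_s$ and weight $c(i,j)/\tau^I_s\le1$. These pieces put amount at most $u$ and mass at most $1$ on each facility.

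By \eqref{eq:planlev}, at most $2N_\tau/\theta=128\ell^3N_\tau$ islands outside $\mathcal K$ use a nonempty plan of level $\tau$. By Lemma~\ref{lem:shrink}, at most $640\ell^2N_\tau$ islands in $\mathcal K$ do. Every plan has fewer than $2\ell$ facilities. So the planned pieces of level $\tau$ have mass at most $400\ell^4N_\tau$.

\smallskip
\emph{Tickets.} Every other piece gets an \emph{anchor}, which is a unit, and a \emph{ticket}, which is a long edge. It inherits the level and the weight of its ticket.
\begin{itemize}
\item Demand that the plan of $I$ leaves unassigned is anchored at $I$ and takes tickets from $E_I$. If $I\notin\mathcal K$, then by \eqref{eq:plan} we can arrange that edge $e$ is the ticket of an amount at most $2f^{I,m_I}_e/z^I_{m_I}\le128\ell^3x_e$. If $I\in\mathcal K$, then by \eqref{eq:plan} and Property~\ref{s:half} we can arrange that this amount is at most $4g_e$.
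\item For each edge $e$ of a free client $j$, an amount $x_e$ is anchored at the unit containing the facility of $e$. If $e$ is long, it is the ticket of this amount. If $e$ is short, the amount takes the long edges of $j$ as tickets, in proportion to their $x$-values. These values sum to at least $1/\ell$, so a long edge $e$ is the ticket of an amount at most $\ell x_e$.
\end{itemize}
In all cases $e$ is the ticket of an amount at most $128\ell^3x_e+4g_e$. By \eqref{eq:res} and Property~\ref{s:load}, the pieces whose tickets use a given block have mass at most $512\ell^4+2560\ell^3\le1000\ell^4$. Those whose tickets have level $\tau$ have mass at most $(256\ell^3+2560\ell^2)N_\tau$. Together with the planned pieces, this proves the bound for the levels.

\smallskip
\emph{Distances.} Consider a piece of client $j$ whose ticket $e$ is an edge of client $j'$. Since $e$ is long, $Q(j')\le100\ell d_e$. Let $i$ be either the facility of $e$, or a facility of the anchor chosen as follows.

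If $j$ is free, choose the facility of the edge that defined the anchor. Then $j'=j$ and $d(j,i)\le d_e$. If $j$ is a resident, choose any facility of its island. Then Claim~\ref{clm:island}, applied to $j'$, gives $Q(j)\le\frac87Q(j')$ and $d(j,i)\le\frac27Q(j')+d_e$.

In every case $d(j,i)+Q(j)\le144\ell d_e$. By Lemma~\ref{lem:reach}, any facility $i'$ in the reach of the anchor, or in the reach of the unit of the ticket's facility, has $d(j,i')\le6400\ell d_e$. Hence $c(i',j)\le\alpha c_e\le\alpha w_e\tau_e$. We will send pieces only to such facilities.

\smallskip
\emph{Heavy pieces.} Put $A=2000\ell^5$. A piece with a ticket is \emph{heavy} if its weight exceeds $A/u$, and \emph{light} otherwise. Each block $b$ selects an open facility in the preceding block of its group, or in $b$ itself if $b$ is first. Such a facility exists by Lemma~\ref{lem:open}, and it lies in the reach of every unit of $b$. It receives all heavy pieces whose tickets use $b$.

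A facility is selected by at most two blocks. So it receives heavy pieces of mass at most $2000\ell^4$, and hence of amount at most $2000\ell^4u/A=u/\ell$.

\smallskip
\emph{Light pieces.} We send each light piece into the reach of its anchor, splitting it if needed, so that planned and light pieces together put amount at most $(1+7/\ell)u$ on each open facility. The planned pieces alone respect this limit, and the reaches in a group are nested. By Hall's theorem it is enough to check each prefix $P$ that contains the first block.

We have to fit into $P$ the planned pieces of its islands and the light pieces anchored in $P$. These consist of demand of residents of $P$, and demand that free clients send to $P$ in the LP. Each resident sends more than $1-1/\ell$ of its demand to its own island in the LP. So by \eqref{lp:cap} their total amount is at most $u\,y(P)/(1-1/\ell)$. For $\ell\ge24$ this is at most $(1+7/\ell)u\cdot(1-4/\ell)y(P)$, and the condition follows from Lemma~\ref{lem:open}.

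A facility receives light pieces of amount at most $2u$, and hence of mass at most $2A$. In total it has amount at most $(1+8/\ell)u\le(1+\epsilon/3)u$, and mass at most $1+2000\ell^4+2A\le\beta$. \qed
\end{proof}

\subsection{Making the assignment integral}

\begin{lemma}\label{lem:integral}
Given an $(\alpha,\beta)$-labelled assignment with $\beta\ge2$, we can compute an integral assignment to the same facilities, with at most $\lceil(1+\epsilon)u\rceil$ clients at each, such that
\[
\tp_m(L)\le\frac{5\alpha\beta}{\epsilon}\,\big(mt+B(t)\big)\qquad\text{for all }m\le k\text{ and }t>0 .
\]
\end{lemma}
\begin{proof}
Let $\bar L_i$ be the fractional load of facility $i$, and $\bar c_j$ the fractional cost of client $j$. Fix $t$. The pieces of level above $t$ cost at most $\alpha\beta B(t)$ in total. The other pieces contribute at most $\alpha\beta t$ to each $\bar L_i$, and at most $2\alpha t$ to each $\bar c_j$. So both $\tp_m(\bar L)$ and $\tp_m(\bar c)$ are at most $\alpha\beta(mt+B(t))$.

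For each client $j$, delete its pieces with $c(i,j)>3\bar c_j/\epsilon$ and rescale the others. By Markov's inequality the scaling factor is at most $1/(1-\epsilon/3)\le3/2$. Each facility now has amount at most $\frac{1+\epsilon/3}{1-\epsilon/3}u\le(1+\epsilon)u$.

As in~\cite{ST}, pour the pieces at each facility into slots of size one, in order of non-increasing $c(i,j)$. This uses at most $\lceil(1+\epsilon)u\rceil$ slots per facility, and gives a fractional matching of all clients to slots. Take an integral matching of all clients in its support.

A client matched to a slot other than the first costs at most the fractional load of the preceding slot, which is full. Hence $L_i\le\frac32\bar L_i+3\bar c_{j(i)}/\epsilon$, where $j(i)$ is the client in the first slot of $i$; the last term is absent if that slot is unmatched. The clients $j(i)$ are distinct, so $\tp_m(L)\le\frac32\tp_m(\bar L)+\frac3\epsilon\tp_m(\bar c)$. \qed
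\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Put a feasible solution with all loads zero in the list, if there is one. Then do the following for every choice of $T$ and $(N_\tau)$.

If $k<\ell$, try every set of $k$ facilities, and solve the basic LP with $y_i=1$ on that set. By \eqref{lp:cap}--\eqref{eq:w}, the edges of any solution form a $(1,2)$-labelled assignment.

If $k\ge\ell$, run the ellipsoid method as in Section~\ref{sec:lp}. If it reaches a point whose layout satisfies \eqref{l:count}--\eqref{l:block}, then Lemmas~\ref{lem:open} and~\ref{lem:route} give at most $k$ facilities and a $((6400\ell)^p,5000\ell^5)$-labelled assignment.

In both cases apply Lemma~\ref{lem:integral} and add the result to the list. Every listed solution has at most $k$ facilities, each with at most $\lceil(1+\epsilon)u\rceil$ clients. For the choice that corresponds to the reference solution the procedure succeeds, by Lemma~\ref{lem:valid}. Claim~\ref{clm:levels} and Lemma~\ref{lem:integral} then give
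\[
\tp_m(L)\le\frac{100\cdot(6400\ell)^p\cdot5000\ell^5}{\epsilon}\,\tp_m(L^*)\qquad\text{for all }m\le k .
\]
The enumerations of at most $2\ell$ facilities take time $n^{O(\ell)}$, and all other steps are polynomial. \qed
\end{proof}

\section{Concluding remarks}

With uniform capacities and a $1+\epsilon$ violation, every monotone symmetric norm of the loads can be approximated within a constant. We do not know whether the violation can be avoided for the maximum load. Our routing needs it to absorb the heavy pieces and the facilities lost to floors and to shrinking.

General capacities are also open in this setting. For the maximum load and $p=1$, a constant violation follows from Theorem~\ref{thm:main}. Guess the optimum $T$ up to a factor of two, add $T/u_i$ to all distances from each facility $i$, and ignore the capacities. The optimum stays $O(T)$, and a load of $O(T)$ then allows only $O(u_i)$ clients at $i$. A violation of $1+\epsilon$ seems to require islands that depend on the capacity scale.

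\end{document}
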